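\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\gap}{\delta_{\min}^{(\alpha)}(N)}
\newcommand{\meas}{\operatorname{meas}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}

\begin{document}

\title{The minimal gap of a typical rectangular billiard}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Blomer, Bourgain, Radziwi\l\l\ and Rudnick showed that for almost every $\alpha>0$, the smallest gap among the first $N$ numbers of the form $\alpha m^2+n^2$ is $N^{-1+o(1)}$. We find its exact order of magnitude. For random $\alpha$ it equals $(\log N)^{2c}(\log\log N)^3/N$, up to a factor which is bounded above and below in probability, where $c=0.086\ldots$ is the multiplication table constant. For almost every $\alpha$ it is $O((\log N)^{2.18}/N)$ for all $N$, and it exceeds $(\log N)/N$ infinitely often.
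\end{abstract}

\maketitle

\section{Introduction}

Let $\alpha>0$ be irrational, and let $\lambda_1<\lambda_2<\cdots$ be the numbers $\alpha m^2+n^2$ with integers $m,n\ge1$. They form the Dirichlet spectrum of a rectangle of aspect ratio $\sqrt\alpha$, and $\lambda_N\asymp N$. In \cite{BBRR}, Blomer, Bourgain, Radziwi\l\l\ and Rudnick asked for the size of
$$\gap=\min_{1\le i<N}(\lambda_{i+1}-\lambda_i).$$
For a Poisson sequence, which is the model proposed by Berry and Tabor for such spectra, the typical size is $1/N$. Write
$$c=1-\frac{1+\log\log2}{\log2}=0.086\ldots,\qquad
\rho(x)=(\log x)^{-c}(\log\log x)^{-3/2}.$$
The following is \cite[Theorems 1.2 and 1.3]{BBRR}.

\begin{thm}\label{old}
For almost all $\alpha>0$ and every $\eps>0$, we have $\gap\ll N^{-1+\eps}$ for all $N$, and $\gap\gg(\log N)^c/N$ infinitely often.
\end{thm}

Carmon \cite{Car}, extending another result of \cite{BBRR}, obtained the bound $N^{-1+\eps}$ for every positive quadratic irrationality, and the bound $1/N$ for a large class of them. For almost all $\alpha$, Aistleitner, El-Baz and Munsch \cite{AEM} showed that gaps of size at most $(\log N)^{2c}/N$ do occur. Blomer and Radziwi\l\l\ \cite{BR} counted the gaps below $N^{-1+\eps}$ asymptotically, and remarked that with more effort their method would reach $(\log N)^A/N$ for some large $A$. These results leave the order of magnitude of the minimal gap undetermined.

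The purpose of this paper is to determine it. We normalize the gap by setting
$$X_N(\alpha)=N\rho(N)^2\,\gap=\frac{N\,\gap}{(\log N)^{2c}(\log\log N)^3}.$$
In section \ref{main sect} we prove:

\begin{thm}\label{main}
Let $I\subset(0,\infty)$ be a compact interval of positive length, let $\eps>0$, and let $N$ be sufficiently large. Then
\begin{align}
\meas\{\alpha\in I:X_N(\alpha)\le s\}&\asymp_I s &&(0<s\le1),\label{lower tail}\\
\meas\{\alpha\in I:X_N(\alpha)>s\}&\ll_{I,\eps}s^{-1/2+\eps}&&(1\le s\le(\log N)^{10}).\label{upper tail}
\end{align}
The Riemann Hypothesis implies \eqref{upper tail} with $s^{-1+\eps}$ in place of $s^{-1/2+\eps}$.\footnote{A proof of the Riemann Hypothesis has recently been announced; see the discussion in \cite{Pi}. We use the hypothesis only where we say so.}
\end{thm}

Thus both $X_N$ and $1/X_N$ are bounded in probability. The minimal gap of a typical rectangle exceeds the Poisson value by a factor of exact order $(\log N)^{2c}(\log\log N)^3$. For individual rectangles we obtain the following.

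\begin{cor}\label{as}
For almost all $\alpha>0$ the following hold.
\begin{enumerate}[(i)]
\item For all $N$ outside a set of logarithmic density zero,
$$(\log N)^{2c}\le N\gap\le(\log N)^{2c}(\log\log N)^6.$$
\item For every $\eps>0$ and all $N\ge2$, $\gap\ll_{\alpha,\eps}(\log N)^{2+2c+\eps}/N$. Under the Riemann Hypothesis the exponent $2+2c$ may be replaced by $1+2c$.
\item $\displaystyle\limsup_{N\to\infty}\frac{N\gap}{\log N\log\log N}=\infty$.
\end{enumerate}
\end{cor}

Parts (ii) and (iii) improve the two halves of Theorem \ref{old}. Part (iii), which has a separate and short proof, also shows that the constant $A$ in the remark of \cite{BR} cannot be $1$ or less. We do not prove that $X_N$ has a limit law, and we do not close the gap between (ii) and (iii).

As in \cite[Section 3]{BBRR} and \cite{Car}, small gaps will come from approximations to $\alpha$ whose numerator and denominator both split into two nearly equal factors.

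\begin{lem}\label{reduction}
Let $\alpha\in I$ be irrational. Let $u=x_1x_2$ and $v=x_3x_4$ be non-squares, with integers $1\le x_i\le C\sqrt x$. Then $\gap\le4|\alpha u-v|$ for all $N\ge C'x$, where $C'$ depends only on $C$ and $I$.
\end{lem}

\begin{proof}
The eigenvalues $\alpha(x_1+x_2)^2+(x_3-x_4)^2$ and $\alpha(x_1-x_2)^2+(x_3+x_4)^2$ are $O(x)$, and they differ by $4(\alpha u-v)\ne0$.
\end{proof}

By Ford's theorem, there are $\asymp\rho(x)^2x^2$ such pairs with $u,v\asymp x$. To prove \eqref{upper tail} we must therefore show that the fractions $v/u$ meet most intervals whose length is a large \emph{constant} times their mean spacing. We use the method of Matom\"aki and Radziwi\l\l\ \cite{MR1,MR2}. Since no unbounded factor may be lost, we first find a positive proportion of the multiplication table to which that method applies (section \ref{div sect}), and prove a sharp mean value estimate for it (section \ref{mean sect}).

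The letters $p,q,r$ denote primes, except in the proof of Corollary \ref{as}(iii). Throughout, $x$ is large, $\rho=\rho(x)$, and $0<\eta\le10^{-3}$ is fixed. Implied constants may depend on $I$ and $\eta$.

\section{Divisibility properties}\label{div sect}

\subsection{Integers with well spread divisors}
Let $H(x,y,2y)$ be the number of integers up to $x$ having a divisor in $(y,2y]$. For squarefree $a$, put
$$\cL(a)=\bigcup_{d\mid a}[\log(d/2),\log d),\qquad L(a)=\meas\cL(a).$$
Let $S(y)=\sum L(a)/a$, summed over squarefree $a$ with all prime factors below $y$. We use two results of Ford \cite{Fo1,Fo2}:
\begin{equation}\label{ford}
H(x,y,2y)\asymp x\rho(y)\quad(3\le y\le\sqrt x),\qquad S(y)\asymp\rho(y)(\log y)^2.
\end{equation}
The second follows from the first by the case $k=1$ of \cite[Theorem 1.7]{Ko}. Directly from the definition, if $ab$ is squarefree and $\tau(b)$ is the number of divisors of $b$, then
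\begin{equation}\label{L}
L(a)\le\log 2a,\qquad L(a)\le L(ab)\le\tau(b)L(a).
\end{equation}

\begin{lem}\label{spread}
For every $\eps>0$ there is $\kappa>0$ such that, for large $y$, the terms with $L(a)<\kappa\log y$ contribute at most $\eps S(y)$ to $S(y)$.
\end{lem}

\begin{proof}
Let $\beta$ be a large constant, and let $b$ and $b_1$ run over the squarefree integers with all prime factors in $[y,y^\beta)$. Fix a term $a$ with $L(a)<\kappa\log y$, and write $\cL=\cL(a)$. Since $\cL(ab)$ is the union of the sets $\cL+\log d$ for $d\mid b$,
$$L(ab)\ge\tau(b)L(a)-\sum_{\{d,d'\}}\meas\big((\cL+\log d)\cap(\cL+\log d')\big),$$
where the sum is over pairs of distinct divisors of $b$. For each pair choose a prime $p$ dividing exactly one of them, say $d=pd_1$, and write $b=pb_1$. Then $d_1$ and $d'$ divide $b_1$.

The set $\cL$ is covered by $O(L(a))$ unit intervals, and the primes $p\ge y$ with $\log p$ in a given unit interval have $\sum1/p\ll1/\log y$. Hence, for every real $\xi$,
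$$\sum_{p\ge y}\frac1p\meas\big((\cL+\log p+\xi)\cap\cL\big)\ll\frac{L(a)^2}{\log y}\le\kappa L(a).$$
By Mertens' theorem, $\sum_b\tau(b)/b\gg\beta^2$ and $\sum_{b_1}\tau(b_1)^2/b_1\ll\beta^4$. If $\kappa\beta^2$ is small enough, it follows that $\sum_bL(ab)/b\gg\beta^2L(a)$. So the terms in question contribute
$$\ll\beta^{-2}S(y^\beta)\ll\beta^{-c}S(y)$$
by \eqref{ford}, with absolute implied constants. Now take $\beta$ large.
\end{proof}

\subsection{Boxes and patterns}
Put $P_k=\exp(k^{3/4})$, and let the \emph{box} $B_k$ be the set of primes in $[P_k,P_{k+1})$. Note that $\log(P_{k+1}/P_k)\le k^{-1/4}$. For large $k$, the prime number theorem gives
$$\nu_k:=|B_k|\asymp P_k/k,\qquad\mu_k:=\sum_{p\in B_k}\frac1p\asymp\frac1k.$$
If a squarefree integer $a$ has no two prime factors in the same box, its \emph{pattern} $\sigma(a)$ is the set of those $k$ for which $B_k$ contains a prime factor of $a$.

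Let $k_0$ be a large absolute constant, and let $k_1\ge k_0$ be an integer with $P_{k_1}\le(\log x)^{12}$. All of our estimates will be uniform in $k_1$. Define sets of integers
$$R_1=\{k_1\},\qquad R_j=[K_j,K_j^4)\quad(2\le j\le J),\qquad\text{where }K_j=k_1^{8^{j-1}}$$
and $J$ is the least index with $K_J\ge(\log\log x)^2$. Then $J\ge2$, and
\begin{align}
k'^2\le k\le k'^{32}\qquad&(k'\in R_{j-1},\ k\in R_j),\label{ranges}\\
(\log\log x)^2\le k\le(\log\log x)^{64}\qquad&(k\in R_J).\label{last range}
\end{align}

\begin{lem}\label{patterns}
There is a family $\cF$ of finite sets of integers $k\ge k_0$ with the following properties, where $\cA$ denotes the set of all integers whose pattern lies in $\cF$.
\begin{enumerate}[(a)]
\item Each $\sigma\in\cF$ omits $k_1$, meets each of $R_2,\dots,R_J$, and satisfies $\sum_{k\in\sigma}k^{-1/4}\le1/2$.
\item Each $a\in\cA$ satisfies $a\le x^\eta$, $L(a)\asymp\log x$ and $\max\sigma(a)\gg\log x$.
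\item We have
$$\sum_{a\in\cA}\frac1a\ll\rho\log x,\qquad
\sum_{\substack{a,b\in\cA\\ \sigma(a)\cap\sigma(b)=\emptyset}}\frac1{ab}\gg(\rho\log x)^2.$$
\end{enumerate}
\end{lem}

\begin{proof}
Let $z=P_{k_0}$, and let $y$ be the largest $P_k$ not exceeding $x^{\eta/400}$. Choose at random a squarefree integer $a$ with all prime factors in $[z,y)$, with probability $L(a)/(aS_0)$. By \eqref{L}, the normalizing constant satisfies
$$S_0\le S(y)\le S_0\prod_{p<z}(1+2/p),$$
so $S_0\asymp\rho(\log x)^2$. Also by \eqref{L},
\begin{equation}\label{prob}
\mathbb P(d\mid a)\le\tau(d)/d.
\end{equation}
We discard the following events. In the first four, the implied constants are absolute and independent of $k_0$.
\begin{enumerate}[(1)]
\item Two prime factors of $a$ share a box. By \eqref{prob}, this has probability $\ll\sum_{k\ge k_0}\mu_k^2\ll1/k_0$.
\item The sum of $k^{-1/4}$ over the occupied boxes exceeds $1/2$. By \eqref{prob} and Markov's inequality, this has probability $\ll k_0^{-1/4}$.
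\item The box $B_{k_1}$ is occupied. This has probability $\ll1/k_0$.
\item For some $2\le j\le J$, no box $B_k$ with $k\in R_j$ is occupied. For a given $j$, this says that $a$ has no prime factor in $[P,P')$, where $\log P=K_j^{3/4}$ and $\log P'=K_j^3$. Let $S'$ be the sum of $L(a')/a'$ over squarefree $a'$ with all prime factors in $[P',y)$. By \eqref{L}, the probability is at most
$$\frac{S'\prod_{z\le p<P}(1+2/p)}{S'\prod_{z\le p<P'}(1+1/p)}\ll\frac{(\log P)^2}{\log P'}=K_j^{-3/2}.$$
The sum over $j$ is $\ll1/k_0$.
\item $a>y^{300}$. By \eqref{prob} the mean of $\log a$ is at most $3\log y$, so this has probability at most $1/100$.
\item $L(a)<\kappa\log y$. By Lemma \ref{spread}, this has probability at most $1/100$ when $\kappa$ is small in terms of $k_0$.
\end{enumerate}
For large $k_0$, the total probability discarded is at most $1/10$. Let $\cF$ be the family of patterns of the remaining integers. Then (a) holds.

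If $a$ and $a'$ have the same pattern $\sigma\in\cF$, matching their prime factors box by box matches their divisors, and
\begin{equation}\label{match}
|\log d-\log d'|\le1/2\quad\text{for matching divisors }d\mid a,\ d'\mid a'.
\end{equation}
Hence $a\le2a'$ and $L(a')\le3L(a)$. Together with \eqref{L}, this gives the first two claims of (b). The third follows from
$$\log x\ll\log a\le2\sum_{k\in\sigma}k^{3/4}\le2(\max\sigma)\sum_{k\in\sigma}k^{-1/4}\le\max\sigma.$$

The first bound in (c) follows from (b) and $\sum_{a\in\cA}L(a)/a\le S_0$. For the second, note that two independent samples occupy a common box with probability at most $\sum_{k\ge k_0}(2\mu_k)^2\le1/10$. So with probability at least $7/10$ both lie in $\cA$ and have disjoint patterns. It remains to use $L(a),L(b)\ll\log x$.
\end{proof}

By (a), every $a\in\cA$ has $\sum_{p\mid a}1/p\ll1$, and so $a/\varphi(a)\ll1$.

\section{Mean values}\label{mean sect}

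\subsection{Known estimates}
If $\cW\subset[-T,T]$ is $1$-separated and $T\ge1$, then by \cite[Theorems 9.4 and 9.6]{IK},
\begin{equation}\label{large values}
\sum_{t\in\cW}\Big|\sum_{n\le Y}a_nn^{it}\Big|^2\ll\big(Y+\min(T,|\cW|\sqrt T)\big)\log(2TY)\sum_{n\le Y}|a_n|^2.
\end{equation}

Put $Q_k(t)=\sum_{p\in B_k}p^{it}$, and let $|t|\le x^2$ and $P_k\le x$. The Vinogradov--Korobov zero-free region gives, for every $A$,
\begin{equation}\label{VK}
Q_k(t)\ll_A\frac{P_k}{1+|t|}+\frac{P_k}{(\log x)^A}\qquad\text{if }\log P_k\ge(\log x)^{0.7}.
\end{equation}
Under the Riemann Hypothesis one has, with no lower bound on $P_k$,
\begin{equation}\label{RH}
Q_k(t)\ll\frac{P_k}{1+|t|}+P_k^{1/2}(\log x)^2.
\end{equation}

Finally, we need a case of \cite[Corollary 1]{BC}.

\begin{lem}[Bettin--Chandee]\label{det}
Let $h\ne0$ and $M_1E_1\asymp M_2E_2$. For $i=1,2$, let $f_i$ be smooth and supported in $[M_i/2,M_i]$, with $f_i^{(j)}\ll_jM_i^{-j}$, and let $\beta_i$ be any sequence supported in $[E_i/2,E_i]$. Then
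\begin{multline*}
\sum_{m_1e_1-m_2e_2=h}f_1(m_1)f_2(m_2)\beta_1(e_1)\beta_2(e_2)\\
=\sum_{(e_1,e_2)\mid h}\frac{(e_1,e_2)}{e_1e_2}\beta_1(e_1)\beta_2(e_2)\int f_1\Big(\frac{\xi+h}{e_1}\Big)f_2\Big(\frac\xi{e_2}\Big)d\xi\\
+O_\eps\big(\|\beta_1\|_2\|\beta_2\|_2(E_1+E_2)^{19/20+\eps}(M_1M_2)^\eps\big).
\end{multline*}
\end{lem}

\subsection{A mean value estimate for fractions}
Let $\cV$ be the set of integers $v=bn\in[x/4,4x]$ such that $b\in\cA$ and $n$ has no prime factor below $x^\eta$. By the sieve and Lemma \ref{patterns}(c), $|\cV|\ll\rho x$.

\begin{lem}\label{mean}
Let $x^{1-\eta}\le U\le x^{1+\eta}$, and let $w\ge0$ be supported on integers $u\in[U,2U]$ with $u/\varphi(u)\ll1$. Suppose that $|f(u,v)|\le w(u)$, and that $f(u,v)=0$ unless $v\in\cV$ and $\gcd(u,v)\le G$, where $G\ge1$. Then for all $T\ge x^{2-\eta}$,
$$\int_{-T}^T\Big|\sum_{u,v}f(u,v)(u/v)^{it}\Big|^2dt\ll GT\rho x\|w\|_2^2+(\rho x\|w\|_1)^2.$$
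\end{lem}

\begin{proof}
Majorize the indicator function of $[-T,T]$ by a non-negative function of integral $O(T)$ whose Fourier transform is supported in $[-1/T,1/T]$. This bounds the integral by
$$O(T)\sum_{|h|\le H_0}\ \sum_{u_2v_1-u_1v_2=h}|f(u_1,v_1)f(u_2,v_2)|,\qquad H_0\asymp Ux/T\le x^{2\eta}.$$
A given fraction arises from at most $G$ pairs $(u,v)$. So the terms with $h=0$ contribute $\ll TG|\cV|\|w\|_2^2$, as required.

Now fix $h\ne0$, write $v_i=b_in_i$, and fix $b_1,b_2\in\cA$. Let $z=x^{\eta/100}$. Let $\theta_d$ be upper bound $\beta$-sieve weights of dimension $2$ and level $x^\eta$, for the primes $p<z$ not dividing $2h$ (see \cite[Lemma 6.3]{IK}). Let $W\ge0$ be a fixed smooth function, compactly supported in $(0,\infty)$, with $W\ge1$ on $[1/4,4]$. The terms with the given $h,b_1,b_2$ sum to at most
\begin{equation}\label{sieved}
\sum_{u_1,u_2}w(u_1)w(u_2)\sum_{b_1u_2n_1-b_2u_1n_2=h}W\Big(\frac{b_1n_1}x\Big)W\Big(\frac{b_2n_2}x\Big)\sum_{d\mid n_1n_2}\theta_d.
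\end{equation}
Here $d$ is squarefree and prime to $h$, while $(n_1,n_2)\mid h$. So there is exactly one factorization $d=d_1d_2$ with $d_i\mid n_i$.

For fixed $d_1,d_2$, split $W$ into $O(1)$ smooth dyadic pieces and apply Lemma \ref{det} with
$$m_i=n_i/d_i,\qquad e_1=b_1d_1u_2,\qquad e_2=b_2d_2u_1.$$
Both products $M_iE_i$ are $\asymp Ux$, and $E_i\ll x^{1+3\eta}$. The error term is therefore $O(x^{0.954}\|w\|_2^2)$. There are $O(x^{6\eta})$ choices of $h,b_1,b_2,d_1,d_2$, so the errors contribute $O(Tx^{0.96}\|w\|_2^2)$ in all, which is acceptable.

The integral in the main term is
$$\mathcal I=\int W\Big(\frac{\xi+h}{xu_2}\Big)W\Big(\frac\xi{xu_1}\Big)d\xi\ll Ux,$$
and it does not depend on $d_1,d_2$. Put $g=(b_1u_2,b_2u_1)$, $g_1=b_1u_2/g$ and $g_2=b_2u_1/g$. Then $(e_1,e_2)=g\,(d_1,g_2)(d_2,g_1)$. Since $(d,h)=1$, this divides $h$ if and only if $g\mid h$ and $(d_1,g_2)=(d_2,g_1)=1$. Hence the main term of \eqref{sieved} is
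$$\sum_{u_1,u_2:\ g\mid h}w(u_1)w(u_2)\frac{g\,\mathcal I}{b_1b_2u_1u_2}\sum_d\theta_d\frac{\omega(d)}d,$$
where $\omega$ is multiplicative, with $\omega(p)=1$ if $p\mid g_1g_2$ and $\omega(p)=2$ otherwise. As $g_1g_2/\varphi(g_1g_2)\ll1$, the fundamental lemma of the sieve gives
$$\sum_d\theta_d\frac{\omega(d)}d\ll\prod_{p<z,\ p\nmid2h}\Big(1-\frac{\omega(p)}p\Big)\ll\frac1{(\log x)^2}\Big(\frac{|h|}{\varphi(|h|)}\Big)^2.$$
Moreover $g/\varphi(g)\ll1$, so
$$\sum_{0<|h|\le H_0,\ g\mid h}g\Big(\frac{|h|}{\varphi(|h|)}\Big)^2\ll H_0.$$
By Lemma \ref{patterns}(c), the main terms contribute in all
$$\ll TH_0\frac xU\|w\|_1^2\Big(\frac1{\log x}\sum_{b\in\cA}\frac1b\Big)^2\ll(\rho x\|w\|_1)^2.\qedhere$$
\end{proof}

If the support of $w$ is spread over $\ell$ dyadic intervals in the same range, the bound holds with an additional factor $\ell^2$.

\section{Proof of Theorem \ref{main}}\label{main sect}

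\subsection{A family of fractions}
For each $\sigma\in\cF$ fix an integer $a_\sigma$ with pattern $\sigma$. Let $\Pi_\sigma$ be the set of primes $p$ with $\log(\sqrt x/p)\in\cL(a_\sigma)$. This means that $\sqrt x<dp\le2\sqrt x$ for some $d\mid a_\sigma$. The set $\cL(a_\sigma)$ is a union of intervals of length $\log2$ and has measure $\asymp\log x$. Hence, for either sign,
\begin{equation}\label{Pi}
\sum_{p\in\Pi_\sigma,\ p\equiv\pm1\ (\mathrm{mod}\ 4)}\frac1p\asymp1.
\end{equation}
With a constant $C_0$ which is large in terms of $I$, define
\begin{align*}
\cM_\sigma&=\{pq:\ p\in\Pi_\sigma,\ p\equiv q\equiv1\ (\mathrm{mod}\ 4),\ x/C_0\le P_{k_1}a_\sigma pq\le C_0x\},\\
\cN_\sigma&=\{pq:\ p\in\Pi_\sigma,\ p\equiv q\equiv3\ (\mathrm{mod}\ 4),\ x\le a_\sigma pq\le2x\}.
\end{align*}
All the primes $p,q$ here exceed $x^{1/3}$. By \eqref{Pi},
$$|\cM_\sigma|\asymp\frac x{P_{k_1}a_\sigma\log x},\qquad|\cN_\sigma|\asymp\frac x{a_\sigma\log x}.$$

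Let $\cP$ be the set of pairs
$$(u,v)=(ram,\ bn),$$
where $r\in B_{k_1}$, the integers $a,b\in\cA$ have disjoint patterns, $m\in\cM_{\sigma(a)}$ and $n\in\cN_{\sigma(b)}$. A pair determines $r,a,m,b,n$. By construction, $u$ and $v$ are coprime non-squares, $u\asymp x$, $u/\varphi(u)\ll1$ and $v\in\cV$. By \eqref{match}, each of $u$ and $v$ has a divisor $dp\asymp\sqrt x$. So Lemma \ref{reduction} applies to every pair in $\cP$.

Write
$$\nu=\nu_{k_1},\qquad Z=\mu_{k_1}\rho^2x^2,$$
and let $\cU$ be the set of first coordinates of pairs in $\cP$. By Lemma \ref{patterns}(c),
\begin{equation}\label{sizes}
\rho x|\cU|\ll Z,\qquad|\cP|\ll Z.
\end{equation}
Put $D(t)=\sum_{(u,v)\in\cP}(u/v)^{it}$. Lemma \ref{mean}, with $w=1_{\cU}$ and $G=1$, gives
\begin{equation}\label{crude}
\int_{-T}^T|D(t)|^2dt\ll Z^2+TZ\qquad(T\ge x^{2-\eta}).
\end{equation}
Membership in $\cP$ depends on $a$ and $b$ only through their patterns, so
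\begin{equation}\label{product}
D(t)=Q_{k_1}(t)\sum_{\substack{\sigma,\sigma'\in\cF\\\sigma\cap\sigma'=\emptyset}}\ \prod_{k\in\sigma}Q_k(t)\prod_{k\in\sigma'}Q_k(-t)\sum_{m\in\cM_\sigma}m^{it}\sum_{n\in\cN_{\sigma'}}n^{-it}.
\end{equation}

\subsection{High frequencies}
We now improve \eqref{crude} by a power of $\nu$, away from $t=0$. Put
$$T_0=\exp\big((\log x)^{1/4}\big),\qquad T_*=Z/\nu,$$
so that $x^{2-\eta}\le T_*\le x^2$.

\begin{prop}\label{high}
Let $\gamma=\frac14-2\eta$, or assume the Riemann Hypothesis and let $\gamma=\frac12-2\eta$. Then
$$\int_{T_0\le|t|\le T_*}|D(t)|^2dt\ll\nu^{-2\gamma}Z^2.$$
\end{prop}

\begin{proof}
We follow the scheme of \cite{MR1}. Let $\gamma_j=\gamma+\eta(1-2^{1-j})$. Let $\cT_j$ be the set of $t$ in the range of integration for which $j$ is the least index such that
$$|Q_k(t)|\le\nu_k^{1-\gamma_j}\quad\text{for all }k\in R_j.$$
Let $\cT_\infty$ be the set of $t$ in that range for which no index $j\le J$ has this property.

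Fix $j\le J$. Every term of \eqref{product} contains a factor $Q_k(t)$ with $k\in R_j$, by Lemma \ref{patterns}(a). Grouping the terms according to the least such $k$, we get
$$D(t)=\sum_{k\in R_j}Q_k(t)D_k(t).$$
Here $D_k(t)$ is a sum of $(u'/v)^{it}$ over distinct pairs $(u',v)$, each satisfying $(pu',v)\in\cP$ for all $p\in B_k$. Let $\cU_k$ be the set of $u'$ that occur. The products $pu'$ are distinct, so $\nu_k|\cU_k|\le|\cU|$. By \eqref{last range}, $u'\asymp x/P_k=x^{1+o(1)}$.

\emph{The set $\cT_1$.} Apply Lemma \ref{mean} with $w=\nu1_{\cU_{k_1}}$ and $G=1$. By \eqref{sizes},
$$\int_{\cT_1}|D|^2\le\nu^{-2\gamma}\int_{-T_*}^{T_*}|\nu D_{k_1}|^2\ll\nu^{-2\gamma}(T_*\nu Z+Z^2)\ll\nu^{-2\gamma}Z^2.$$

\emph{The sets $\cT_j$ with $2\le j\le J$.} For $k\in R_j$ and $k'\in R_{j-1}$, let $\ell=\ell(k,k')$ be the least integer with $\nu_{k'}^\ell\ge\nu_k$. Consider
$$E_{k,k'}(t)=\nu_kD_k(t)\,\big(Q_{k'}(t)/\nu_{k'}\big)^\ell.$$
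This has the form treated in Lemma \ref{mean}, with
$$w(u'')=\nu_k\nu_{k'}^{-\ell}\,\#\{(u',p_1,\dots,p_\ell)\in\cU_k\times B_{k'}^\ell:\ u'p_1\cdots p_\ell=u''\}.$$
Clearly $\|w\|_1\le|\cU|$. Each $u''$ has at most $\ell+1$ prime factors in $B_{k'}$, counted with multiplicity, so $w(u'')\le(\ell+1)!$. The $u''$ lie in $O(\ell)$ dyadic intervals of size $x^{1+o(1)}$, and satisfy $u''/\varphi(u'')\ll1$. Since $v$ is prime to $u'$ and has at most one prime factor in $B_{k'}$, we may take $G=3P_{k'}$. The lemma and \eqref{sizes} give
$$\int_{-T_*}^{T_*}|E_{k,k'}|^2\ll\ell^2(\ell+1)!\,P_{k'}Z^2.$$

If $t\in\cT_j$, then $|Q_{k'}(t)|/\nu_{k'}>\nu_{k'}^{-\gamma_{j-1}}$ for some $k'\in R_{j-1}$. Using also $\nu_{k'}^\ell\le\nu_k\nu_{k'}$ and $\gamma_{j-1}\le1/2$, we obtain
\begin{align*}
\int_{\cT_j}|Q_kD_k|^2&\le\sum_{k'\in R_{j-1}}\nu_k^{-2\gamma_j}\nu_{k'}^{2\ell\gamma_{j-1}}\int_{-T_*}^{T_*}|E_{k,k'}|^2\\
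&\ll Z^2\nu_k^{-2(\gamma_j-\gamma_{j-1})}\sum_{k'\in R_{j-1}}\ell^2(\ell+1)!\,P_{k'}^2.
\end{align*}
By \eqref{ranges}, $\log P_{k'}\le k^{3/8}$ and $\ell\ll k^{3/4-3/128}$. So the last sum is at most $\exp(O(k^{0.73}))$. On the other hand $k\ge K_j$ implies $2^j\ll\log k$, and so
$$(\gamma_j-\gamma_{j-1})\log\nu_k\gg k^{3/4}/\log k.$$
It follows that $\|Q_kD_k\|_{L^2(\cT_j)}\ll Z\exp(-k^{0.7})$. The ranges $R_j$ are disjoint, and $k\ge k_1^8$ for $j\ge2$. Summing over $k$ and $j$ gives
$$\sum_{j=2}^J\|D\|_{L^2(\cT_j)}\ll Ze^{-k_1}\ll Z/\nu.$$

\emph{The set $\cT_\infty$.} For each $t\in\cT_\infty$ there is $k\in R_J$ with
\begin{equation}\label{big}
|Q_k(t)|>\nu_k^{1-\gamma-\eta}.
\end{equation}
By \eqref{last range}, we have $P_k\le T_0$ and $\log x=\nu_k^{o(1)}$. Under the Riemann Hypothesis, \eqref{RH} gives $|Q_k(t)|\le\nu_k^{1/2+o(1)}$, so $\cT_\infty$ is empty and we are done.

Now let $\gamma=\frac14-2\eta$, and let $\cW\subset\cT_\infty$ be $1$-separated. Fix $k\in R_J$, and let $\ell$ be the least integer with $\nu_k^\ell\ge x^2$. The polynomial $Q_k^\ell$ has length at most $(Ck\nu_k)^\ell$ for an absolute constant $C$, and the squares of its coefficients sum to at most $\ell!\,\nu_k^\ell$. By \eqref{last range}, $(Ck\ell)^\ell=x^{o(1)}$ and $\nu_k^\ell=x^{2+o(1)}$. So \eqref{large values} shows that \eqref{big} holds for at most $x^{4(\gamma+\eta)+o(1)}$ points of $\cW$. Summing over $k$, we find $|\cW|\le x^{1-3\eta}$.

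For $\sigma,\sigma'\in\cF$, the Dirichlet polynomial
$$E_{\sigma,\sigma'}(t)=\sum_{m\in\cM_\sigma}\sum_{n\in\cN_{\sigma'}}(mn)^{it}$$
has coefficients $0$ and $1$. Its length is $Y\asymp x^2/(P_{k_1}a_\sigma a_{\sigma'})$, so $Y\ge x^{2-3\eta}\ge|\cW|\sqrt{T_*}$. Since $\cW$ was arbitrary, \eqref{large values} yields
$$\|E_{\sigma,\sigma'}\|_{L^2(\cT_\infty)}\ll\frac{x^2(\log x)^{1/2}}{P_{k_1}a_\sigma a_{\sigma'}}.$$
In each term of \eqref{product}, the last two sums have a product of absolute value $|E_{\sigma,\sigma'}(t)|$. For $k=\max\sigma$, Lemma \ref{patterns}(b) gives $\log P_k\gg(\log x)^{3/4}$, so $|Q_k(t)|\ll\nu_k(\log x)^{-20}$ by \eqref{VK}. We bound all the other factors $Q_k$ trivially. Note that $\prod_{k\in\sigma}\nu_k$ is the number of integers with pattern $\sigma$, and each of these is $\asymp a_\sigma$. Therefore
$$\|D\|_{L^2(\cT_\infty)}\ll\frac{\mu_{k_1}x^2}{(\log x)^{19}}\Big(\sum_{a\in\cA}\frac1a\Big)^2\ll\frac Z{(\log x)^{17}}\ll\frac Z\nu.$$
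This completes the proof.
\end{proof}

\subsection{The upper tail}
Fix a smooth function $\phi\ge0$ of integral $1$, supported in $[-1,1]$, with $\phi\ge1/2$ on $[-1/2,1/2]$. Put
$$F_T(\xi)=\sum_{(u,v)\in\cP}T\phi\big(T(\xi-\log(v/u))\big).$$
Its Fourier transform is $D(t)\widehat\phi(t/T)$. Take $x=N/C'$, with $C'$ as in Lemma \ref{reduction}. For irrational $\alpha\in I$ and $T\ge1$, that lemma shows that
\begin{equation}\label{detect}
F_T(\log\alpha)>0\quad\Longrightarrow\quad X_N(\alpha)\ll\rho^2x^2/T.
\end{equation}

At the coarse scale $T_1=T_0^2$, we claim that
\begin{equation}\label{coarse}
F_{T_1}(\xi)\gg Z\qquad(\xi\in\log I).
\end{equation}
Indeed, fix $r$, $a$ and $v=bn$ as in the definition of $\cP$, and a prime $p\in\Pi_{\sigma(a)}$ with $p\equiv1\pmod4$. By the prime number theorem modulo $4$, with its classical error term, there are $\gg x/(rapT_1\log x)$ primes $q\equiv1\pmod4$ with
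$$|\xi-\log(v/rapq)|\le1/(2T_1).$$
If $C_0$ is large enough, then $pq\in\cM_{\sigma(a)}$ for all of them, and each product $pq$ arises at most twice. Summing over $p$, $r$, $n$, $a$ and $b$, we get from \eqref{Pi} and Lemma \ref{patterns}(c) that
$$F_{T_1}(\xi)\gg\frac{\mu_{k_1}x^2}{(\log x)^2}\sum_{\sigma(a)\cap\sigma(b)=\emptyset}\frac1{ab}\gg Z.$$

Now let $T=T_*\nu^{-\eta}$. By Plancherel's theorem,
$$\int|F_T-F_{T_1}|^2d\xi\ll\int|D(t)|^2\,\big|\widehat\phi(t/T)-\widehat\phi(t/T_1)\big|^2dt.$$
For $|t|\le T_0$ the difference on the right is $O(1/T_0)$ and $D(t)\ll Z$, so this range contributes $O(Z^2/T_0)$. The range $T_0\le|t|\le T_*$ contributes $O(\nu^{-2\gamma}Z^2)$, by Proposition \ref{high}. For $|t|>T_*$ the difference is $O((T/|t|)^{1/\eta})$, and \eqref{crude} on dyadic ranges gives a contribution $O(Z^2/\nu^2)$. In view of \eqref{coarse},
$$\meas\{\alpha\in I:F_T(\log\alpha)=0\}\ll\nu^{-2\gamma}.$$
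For all other irrational $\alpha\in I$, \eqref{detect} gives $X_N(\alpha)\ll\nu^{1+\eta}/\mu_{k_1}$. Hence $X_N(\alpha)\le C_1\nu^{1+2\eta}$, with a constant $C_1\ge1$ independent of $k_1$.

In proving \eqref{upper tail} we may assume that $s$ is large. Let $k_1$ be the largest integer with $C_1\nu_{k_1}^{1+2\eta}\le s$. Then $k_1\ge k_0$, and $P_{k_1}\le(\log x)^{12}$ because $s\le(\log N)^{10}$. Also $\nu\asymp s^{1/(1+2\eta)}$. So the measure in \eqref{upper tail} is $O(s^{-2\gamma/(1+2\eta)})$. Taking $\eta$ small in terms of $\eps$ proves \eqref{upper tail} and its conditional improvement.

\subsection{The lower tail}
For the lower bound in \eqref{lower tail}, take $k_1=k_0$, $\eta=10^{-3}$ and $T=C_2Z/s$, with $C_2$ a large constant. By \eqref{detect}, $F_T(\log\alpha)>0$ implies $X_N(\alpha)\le s$. Integrating \eqref{coarse} over the middle fifth of $\log I$, we see that $\gg Z$ pairs have $\log(v/u)$ in the middle third of $\log I$. Hence $\int_{\log I}F_T\gg Z$. On the other hand, $\int F_T^2\ll TZ$ by \eqref{crude} and Plancherel's theorem. By the Cauchy--Schwarz inequality, $F_T$ is positive on a subset of $\log I$ of measure $\gg Z/T\gg s$.

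The upper bound is a first moment estimate, refining the one behind \cite[Theorem 1.3]{BBRR}. Suppose that $\gap\le\Delta:=s/(N\rho(N)^2)$. Then $|\alpha u-v|\le\Delta$, where $u=m^2-m'^2$ and $v=n'^2-n^2$ come from two of the first $N$ eigenvalues. Since $\Delta$ is small, we may assume that $u,v>0$ and $u\asymp v$. Both lie in the set $\mathcal E=\{ij:1\le i\le j\le Y\}$, for some $Y\asymp\sqrt N$.

Let $N^{2/3}\ll U\le Y^2$. An element $ij\in\mathcal E\cap(U,2U]$ has $U/Y<i\le\sqrt{2U}$. Covering this range by dyadic intervals and using \eqref{ford}, we get
$$|\mathcal E\cap(U,2U]|\ll U\rho(N)\log(4Y^2/U).$$
A pair $(u,v)$ with $u\asymp U$ accounts for a set of $\alpha$ of measure $O(\Delta/U)$. Counting the pairs with $u\le N^{2/3}$ trivially, and summing over dyadic $U\le Y^2$ for the rest, we find that the total measure is
$$\ll\Delta N^{2/3}+\Delta\rho(N)^2\sum_UU\log^2(4Y^2/U)\ll\Delta N\rho(N)^2=s.$$
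This completes the proof of Theorem \ref{main}.\qed

\subsection{Proof of Corollary \ref{as}}
For (i) and (ii) it suffices to consider $\alpha\in I$. Note that $\gap$ is non-increasing in $N$.

(i) Let $\mathcal E_j$ be the set of $\alpha\in I$ for which $X_{2^j}(\alpha)$ lies outside $[(\log j)^{-5/2},(\log j)^{5/2}]$. By Theorem \ref{main}, $\meas\mathcal E_j\ll(\log j)^{-9/8}$, so $\sum_j\meas(\mathcal E_j)/j<\infty$. For almost every $\alpha$, the indices $j$ with $\alpha\in\mathcal E_j$ therefore have a finite sum of reciprocals, and hence density zero. The required inequalities hold for $2^j\le N<2^{j+1}$ whenever $j$ is large and $\alpha\notin\mathcal E_j\cup\mathcal E_{j+1}$.

(ii) Apply \eqref{upper tail} with $N=2^j$ and $s=j^{2+\eps/2}$, or with $s=j^{1+\eps/2}$ under the Riemann Hypothesis. For small $\eps$ these values are admissible. If the exponent in \eqref{upper tail} is taken close enough to its limit, the resulting measures are summable over $j$, and the Borel--Cantelli lemma applies.

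(iii) Let $\mathcal Q$ be the set of large integers $q$ having a prime factor greater than $q^{2/3}$. Put $\Lambda(q)=\log q\,\log\log q\,\log\log\log q$. By Mertens' theorem, $\sum_{q\in\mathcal Q,\,q\le y}\varphi(q)/q\gg y$ for large $y$, so
$$\sum_{q\in\mathcal Q}\frac{\varphi(q)}q\cdot\frac1{q\Lambda(q)}=\infty.$$
By the Duffin--Schaeffer conjecture, proved in \cite{KM}, almost every $\alpha$ has infinitely many reduced approximations $p/q$ with $q\in\mathcal Q$ and $|q\alpha-p|<1/(q\Lambda(q))$.

Given one of them, choose $N\asymp q\Lambda(q)$ with $\lambda_N\le\alpha q\Lambda(q)/2$. Two distinct eigenvalues among the first $N$ differ by $|\alpha u-v|$, where $u=m^2-m'^2$ and $m^2,m'^2\le q\Lambda(q)/2$. If $up=vq$, then $u$ is a non-zero multiple of $q$. The large prime factor of $q$ then divides one of the non-zero integers $m\pm m'$, which is impossible for large $q$. Hence
$$|\alpha u-v|\ge\frac1q-\frac{|u|}{q^2\Lambda(q)}\ge\frac1{2q}.$$
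Thus $N\gap\gg\Lambda(q)\asymp\Lambda(N)$ for infinitely many $N$.\qed

\subsection{Comparison to previous results}
The approximations in \cite{Car} factor because of cyclotomic identities. For irrational $\alpha\in\Q_{>0}\cdot(K^\times)^2$, with $K$ a real quadratic field, they give $\gap\ll1/N$ for all $N$. Theorem \ref{main} shows that such rectangles are exceptional, since for them $X_N\to0$.

For typical $\alpha$, the use of a second moment and of Dirichlet polynomials is due to \cite{BBRR}. There, cancellation comes from auxiliary factors whose size is a small power of $N$, and this accounts for the loss of $N^\eps$. The ideas of \cite{MR1} were brought to the problem in \cite{BR}. Combining them with a sieve, so as to treat a sparse multiplicative set at its own mean spacing with a power saving in the exceptional set, is the theme of \cite{MR2}. The integers $apq$, with $p$ located by means of $\cL(a)$, come from Ford's lower bound \cite{Fo2}.

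Two things are added here. First, the multiplication table is not a multiplicative set. Lemma \ref{patterns} finds a positive proportion of it which is invariant under exchanging primes within boxes and is dominated by a sieve. Second, we work with reduced fractions and sieve on the determinant equation. This makes both terms in Lemma \ref{mean} sharp up to constants.

We expect that $X_N$, divided by its median, tends to an exponential law, and that the exponent $1$ in Corollary \ref{as}(iii) is the correct one for all large $N$. Both statements appear to need information beyond the second moment, and we leave them open.

\end{document}
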